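\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=25mm,bottom=25mm,left=30mm,right=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\proj}{proj}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
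\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}

\title[Stability manifolds need not be simply connected]{Stability manifolds of finite-dimensional algebras need not be simply connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a symmetric algebra with six simple modules whose stability manifold has a principal component with infinitely generated fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Bridgeland \cite{Br07} attached to a triangulated category a complex manifold of stability conditions. For K3 surfaces he conjectured that the principal component is simply connected \cite{Br08}, and Bayer and Bridgeland \cite{BB} proved this in Picard rank one. Simple connectedness is also known for Kleinian singularities \cite{BT}, for the local projective plane \cite{BM} and for the $3$-Calabi--Yau categories of unpunctured marked surfaces \cite{KQ}. Components of finite type are contractible \cite{QW}, and so is the stability manifold of a silting-discrete finite-dimensional algebra \cite{PSZ}. These results support the folklore expectation that components of stability manifolds are contractible, or at least simply connected.

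Contractibility was recently disproved by Chen, Huang, Qiu and Yu \cite{CHQY1,CHQY2}, using strata of differentials. Their obstruction lies in the higher homotopy groups. Disconnected stability manifolds of projective varieties were found by Nordskova \cite{No}. The work closest to the question of the fundamental group concerns Fukaya categories of surfaces. There the correspondence of Haiden, Katzarkov and Kontsevich \cite{HKK} ties this group to the kernel of the monodromy of a stratum, and that kernel is non-trivial for a stratum of holomorphic differentials in genus three by results of Wajnryb \cite{Wa} and of Looijenga and Mondello \cite{LM}. This route involves flat surfaces of finite area and gives no example coming from a finite-dimensional algebra.

In Theorem \ref{t:main} we show that simple connectedness fails for the bounded derived category of a finite-dimensional algebra. Central charges are defined on the full Grothendieck group, and the component is the one containing the standard heart. Its fundamental group maps onto a free group of infinite rank. In Corollary \ref{c:CY} we realize the same space as a component for a $4$-Calabi--Yau category. The proofs are algebraic and make no use of differentials.

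\section{Background on stability conditions and tilting complexes}

Fix a field $k$. Modules are right modules. Let $\cD$ be a triangulated category such that $K_0(\cD)$ is free of finite rank.

A \emph{stability condition} $\sigma=(Z,\cP)$ on $\cD$ consists of a homomorphism $Z\colon K_0(\cD)\to\CC$ and a slicing $(\cP(\phi))_{\phi\in\mathbb{R}}$ in the sense of \cite{Br07}, such that
\begin{itemize}
\item $Z(E)\in\mathbb{R}_{>0}\,e^{\ii\pi\phi}$ for all $0\neq E\in\cP(\phi)$;
\item for some norm on $K_0(\cD)\otimes\mathbb{R}$, we have $\|[E]\|\leq|Z(E)|$ for all such $E$.
\end{itemize}
The second condition is the \emph{support property}. It selects the components of maximal dimension in the space of \cite{Br07}; see \cite[Proposition B.4]{BM}.

Each $\cP(\phi)$ is an abelian category of finite length. Its non-zero objects are called \emph{semistable} of phase $\phi$, and its simple objects \emph{stable}. The \emph{heart} of $\sigma$ is $\cP((0,1])$. For $E\neq0$, let $\phi^+_\sigma(E)$ and $\phi^-_\sigma(E)$ be the largest and smallest phases of the Harder--Narasimhan (HN) factors $E_j$ of $E$, and let $m_\sigma(E)=\sum_j|Z(E_j)|$ be the \emph{mass}. The set $\Stab(\cD)$ of stability conditions is topologized by the generalized metric
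\[
d(\sigma,\tau)=\sup_{E\neq0}\ \max\Big\{|\phi^+_\sigma(E)-\phi^+_\tau(E)|,\ |\phi^-_\sigma(E)-\phi^-_\tau(E)|,\ \Big|\log\frac{m_\sigma(E)}{m_\tau(E)}\Big|\Big\}.
\]
\emph{Rotation} by $s\in\mathbb{R}$ replaces $Z$ by $e^{-\ii\pi s}Z$ and $\cP(\phi)$ by $\cP(\phi+s)$.

\begin{theorem}[properties of $\Stab$]\label{t:stab}\leavevmode
\begin{enumerate}
\item \cite{Br07,Ba} The map $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(K_0(\cD),\CC)$.
\item \cite{Wo} Every component of $\Stab(\cD)$ is complete for $d$.
\item \cite[Proposition 3.3]{Ik} For a triangle $E'\to E\to E''\to E'[1]$, we have $m_\sigma(E)\leq m_\sigma(E')+m_\sigma(E'')$.
\item \cite[Lemma 5.2]{Br09} Let $\cH$ be the heart of a bounded $t$-structure, of finite length and with finitely many simple objects. Each $Z$ with positive imaginary part on these objects defines a unique stability condition with heart $\cH$, and it depends continuously on $Z$.
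\end{enumerate}
\end{theorem}

Let $B$ be a $k$-algebra. A complex $T\in K^b(\proj B)$ is \emph{silting} if $\thick(T)=K^b(\proj B)$ and $\Hom(T,T[n])=0$ for $n>0$. It is \emph{tilting} if this vanishing holds for all $n\neq0$. Suppose that $T=N\oplus X$ and that $X'$ is the cone of a left $(\add N)$-approximation of $X$. Then $T'=N\oplus X'$ is called a \emph{left mutation} of $T$. It fits into a triangle
\begin{equation}\label{e:two-term}
U_1\to U_0\to T'\to U_1[1],\qquad U_0,U_1\in\add T.
\end{equation}

\begin{theorem}[properties of tilting complexes]\label{t:tilting}\leavevmode
\begin{enumerate}
\item \cite[Theorem 2.31]{AI} A left mutation of a silting complex is silting.
\item \cite{Ri,Ke} Let $T$ be tilting and fix an algebra isomorphism $E\cong\End(T)$. Then $T$, with its action of $E$, is isomorphic in $D(B)$ to a complex of $E$-$B$-bimodules $\widetilde T$, and $-\Lo_E\widetilde T\colon D(E)\to D(B)$ is an equivalence. In particular, if $\dim_kB<\infty$, then
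\[
\cH_T=\{M\in D^b(\modu B)\mid \Hom(T,M[n])=0\text{ for }n\neq0\}\simeq\modu E
\]
is the heart of a bounded $t$-structure.
\item \cite{HKM} Let $\dim_kB<\infty$, and let $T,T'$ be tilting complexes related by a triangle \eqref{e:two-term}. Then $\mathcal{T}=\cH_T\cap\cH_{T'}$ and $\mathcal{F}=\cH_T\cap\cH_{T'}[-1]$ form a torsion pair in $\cH_T$, and $\cH_{T'}$ is the extension closure of $\mathcal{T}$ and $\mathcal{F}[1]$.
\end{enumerate}
\end{theorem}

\section{Fundamental groups of stability manifolds}

\subsection{Background on orders and the projection to the generic fibre}\label{ss:orders}

Put $\cO=k[[t]]$ and $K=k((t))$. Let $\Lambda$ be an $\cO$-algebra which is free of finite rank over $\cO$ and such that $\Lambda_K=\Lambda\otimes_\cO K$ is semisimple. Set
\[
A=\Lambda/t\Lambda,\qquad \cD=D^b(\modu A).
\]
The \emph{principal component} $\Stab^\circ(\cD)$ is the component containing the stability conditions with heart $\modu A$.

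For $L\in D(\Lambda)$ we write $L_K=L\otimes_\cO K$ and $\overline L=L\Lo_\Lambda A$. As a complex over $\Lambda$, the reduction $\overline L$ is the cone of $t\colon L\to L$. We use three standard facts.
\begin{itemize}
\item[(R1)] For $L,L'\in D^b(\modu\Lambda)$, the $\cO$-module $H=\Hom(L,L')$ is finitely generated, $H\otimes_\cO K=\Hom(L_K,L'_K)$, and $H/tH$ embeds in $\Hom_\cD(\overline L,\overline{L'})$.
\item[(R2)] For $G\in\cD$, regarded as a complex over $\Lambda$, the counit of adjunction lies in a triangle $G[1]\to\overline G\to G\to G[2]$.
\item[(R3)] For $L\in D^b(\modu\Lambda)$, the class $[\overline L]\in K_0(\cD)$ depends only on $L_K$.
\end{itemize}

\begin{definition}
Let $V$ be a simple $\Lambda_K$-module. A \emph{model} of $V$ is an object $L\in D^b(\modu\Lambda)$ with $L_K\cong V$. We put $\gamma_V=[\overline L]$.
\end{definition}

Any $\Lambda$-lattice in $V$ is a model, so $\gamma_V\neq0$. The next lemma is proved by the elementary modifications of Langton \cite{La}, which were adapted to complexes in \cite{AP,BLM}. Here a stability condition is given only on the special fibre, so we include the argument.

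\begin{lemma}\label{l:langton}
For every $\sigma\in\Stab(\cD)$, each simple $\Lambda_K$-module $V$ has a model $L$ such that $\overline L$ is $\sigma$-semistable.
\end{lemma}

\begin{proof}
By the support property, semistable objects of bounded mass have only finitely many classes. Hence only finitely many masses lie below any given bound, and we may choose a model $L_0$ for which $m_\sigma(\overline{L_0})$ is minimal. Suppose that no model has semistable reduction.

Given a model $L_n$, put $E_n=\overline{L_n}$. Let $F_n\to E_n\to G_n$ be the triangle in which $G_n$ is the HN factor of smallest phase. Both $F_n$ and $G_n$ are non-zero. Let $L_{n+1}\to L_n$ be the fibre of the adjoint map $L_n\to G_n$. Then $L_{n+1}$ is again a model. By (R2) and the octahedral axiom for $E_n\to\overline{G_n}\to G_n$, there is a triangle
\begin{equation}\label{e:modification}
G_n\to E_{n+1}\to F_n\to G_n[1],
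\end{equation}
and the map $E_{n+1}\to E_n$ is the composite $E_{n+1}\to F_n\to E_n$.

By Theorem \ref{t:stab}(3), every $E_n$ has the minimal mass. By \eqref{e:modification}, the numbers $\phi^-_\sigma(E_n)$ do not decrease and the numbers $\phi^+_\sigma(E_n)$ do not increase. The $G_n$ have finitely many classes, so after discarding finitely many terms they all have the same phase $\phi$.

Let $G_{n+1}\to C$ be the cokernel in $\cP(\phi)$ of $G_n\to E_{n+1}\to G_{n+1}$. The composite $E_{n+1}\to C$ factors through $F_n$, whose phases exceed $\phi$, so it is zero. Then $G_{n+1}\to C$ factors through $F_{n+1}[1]$ and is zero as well. Thus the maps $G_n\to G_{n+1}$ are epimorphisms in a category of finite length. Discarding more terms, we may assume that they are all isomorphisms. Then the composites $F_{n+1}\to E_{n+1}\to F_n$ are isomorphisms too.

Let $M$ be the homotopy limit of the $L_n$ in $D(\Lambda)$, and form a triangle
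\[
M\to L_0\to M'\to M[1].
\]
Reduction commutes with products, and the spaces $H^j(E_n)$ are finite-dimensional. Hence
\[
H^j(\overline M)=\varprojlim H^j(E_n)=\varprojlim H^j(F_n)=H^j(F_0).
\]
So $\overline M\to E_1\to F_0$ is an isomorphism, and consequently $\overline{M'}\cong G_0$.

We check that $M$ lies in $D^b(\modu\Lambda)$. As $\cO$ is complete, $\RHom_\cO(K,-)$ vanishes on finitely generated $\cO$-modules. It therefore vanishes on each $L_n$ and on $M$. As $\cO$ is hereditary, it also vanishes on each $H=H^j(M)$. The quotient $H/tH$ embeds in $H^j(F_0)$, so $H=H'+tH$ for a finitely generated $\cO$-submodule $H'$. The module $H/H'$ is divisible and $\Hom_\cO(K,H/H')=0$, so $H=H'$. By Nakayama's lemma, $H=0$ whenever $H^j(F_0)=0$. Thus $M$ and $M'$ lie in $D^b(\modu\Lambda)$.

Since $\Hom(F_0,G_0[-1])=0$, fact (R1) and Nakayama's lemma give $\Hom(M_K,M'_K[-1])=0$. The algebra $\Lambda_K$ is semisimple, so the connecting map $M'_K[-1]\to M_K$ vanishes as well, and $V\cong M_K\oplus M'_K$. Therefore $M$ or $M'$ is a model of $V$. Both $F_0$ and $G_0$ have smaller mass than $E_0$, which is a contradiction.
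\end{proof}

Let $\phi_V(\sigma)$ be the phase of $\overline L$ for a model $L$ as in Lemma \ref{l:langton}. A stability condition on $D^b(\modu\Lambda_K)$ amounts to a mass and a phase for each simple module. So the following statement provides a continuous projection $\Stab(\cD)\to\Stab(D^b(\modu\Lambda_K))$.

\begin{proposition}\label{p:projection}
The function $\phi_V\colon\Stab(\cD)\to\mathbb{R}$ is well defined and continuous, and $Z(\gamma_V)\in\mathbb{R}_{>0}\,e^{\ii\pi\phi_V(\sigma)}$ for every $\sigma=(Z,\cP)$.
\end{proposition}

\begin{proof}
Let $L$ and $L'$ be models of $V$. By (R1), there are non-zero maps between $\overline L$ and $\overline{L'}$ in both directions. If $\overline{L'}$ is $\tau$-semistable of phase $\psi$, it follows that
\[
\phi^-_\tau(\overline L)\leq\psi\leq\phi^+_\tau(\overline L).
\]
If moreover $\overline L$ is $\sigma$-semistable of phase $\phi$, then $|\psi-\phi|\leq d(\sigma,\tau)$. This gives the first two assertions. The last holds because $[\overline L]=\gamma_V$.
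\end{proof}

We also need paths in $\Stab(\cD)$. For a tilting complex $T$ over $A$, define a linear form on $K_0(\cD)$ by $[T](M)=\sum_n(-1)^n\dim_k\Hom(T,M[n])$. It is positive on the non-zero objects of $\cH_T$. Let $\sigma_T$ be the stability condition with heart $\cH_T$ and central charge $\ii[T]$. It depends only on the isomorphism class of $T$.

\begin{lemma}\label{l:path}
Let $T,T'$ be tilting complexes over $A$ related by a triangle \eqref{e:two-term}. There is a path from $\sigma_T$ to $\sigma_{T'}$ along which the central charge, taken up to a non-zero scalar, runs through $[T]+\ii s[T']$ as $s$ goes from $0$ to $\infty$.
\end{lemma}

\begin{proof}
First keep the heart $\cH_T$ and use the central charges $-s[T']+\ii[T]$ for $0\leq s\leq1$. Let $(Z,\cP)$ be the endpoint. In the notation of Theorem \ref{t:tilting}(3), the form $[T']$ is positive on the non-zero objects of $\mathcal{T}$ and negative on those of $\mathcal{F}$. Since $\mathcal{T}$ is closed under quotients and $\mathcal{F}$ under subobjects, we get $\mathcal{T}\subseteq\cP((\frac12,1])$ and $\mathcal{F}\subseteq\cP((0,\frac12])$. So the heart $\cH_{T'}$ is contained in the heart $\cP((\frac12,\frac32])$, and the two are equal.

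Next rotate by amounts increasing from $0$ to $\frac12$. We arrive at the heart $\cH_{T'}$ with central charge $-\ii Z=[T]+\ii[T']$. Finally keep this heart and shrink the real part linearly to zero.
\end{proof}

\subsection{Main result}

We now choose $\Lambda$ so that three of the classes $\gamma_V$ are linearly dependent. Proposition \ref{p:projection} then maps $\Stab(\cD)$ to a sphere with three punctures. The plan is to lift two free generators of its fundamental group to paths, using two autoequivalences whose actions on $\Lambda$ commute.

Let
\[
R=k[[x,y]]/(xy),\qquad t=x^6+y^3,
\]
and grade $R$ by $\ZZ/6$ with $x$ of weight $1$ and $y$ of weight $2$. The annihilator of any positive power of $x$ is $yR$, that of any positive power of $y$ is $xR$, and $xR\cap yR=0$. The weight spaces are free over $\cO=k[[t]]$, with the following bases:
\[
R_0:1,x^6;\qquad R_1:x;\qquad R_2:x^2,y;\qquad R_3:x^3;\qquad R_4:x^4,y^2;\qquad R_5:x^5.
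\]
For $j\in\ZZ/6$, let $P_j=R(j)$ be the shifted graded module, so that $\Hom(P_j,P_l)=R_{l-j}$. Put $\Lambda=\End(\bigoplus_jP_j)$. We identify $\Lambda$-modules with graded $R$-modules, and $\Lambda$ with $\bigoplus_jP_j$. The algebra $A=\Lambda/t\Lambda$ has dimension $54$, and its modules are the $\ZZ/6$-graded modules over
\[
k[x,y]/(xy,\ x^6+y^3).
\]
Its simple modules are the tops $S_j$ of the $P_j$.

Since $R[t^{-1}]=k((x))\times k((y))$, we have $\Lambda_K\cong\mathrm{M}_6(K)\times\mathrm{M}_3(K)\times\mathrm{M}_3(K)$. Its simple modules $V_0,V_1,V_2$ can be numbered so that $(P_j)_K$ is $V_0\oplus V_1$ for odd $j$ and $V_0\oplus V_2$ for even $j$. The classes $\gamma_l=\gamma_{V_l}$ are
\begin{equation}\label{e:relation}
\gamma_1=[S_1]+[S_3]+[S_5],\qquad\gamma_2=[S_0]+[S_2]+[S_4],\qquad\gamma_0=\gamma_1+\gamma_2.
\end{equation}

\begin{lemma}\label{l:duality}
For $U,U'\in K^b(\proj\Lambda)$, the complexes $\Hom^\bullet(U,U')$ and $\Hom^\bullet(U',U)$ are $\cO$-dual to each other. Every silting complex $T$ over $\Lambda$ is tilting, $\End(T)$ is free over $\cO$, and $\overline T$ is a tilting complex over $A$.
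\end{lemma}

\begin{proof}
Let $\lambda\colon R_0\to\cO$ be the $\cO$-linear map with $\lambda(1)=0$ and $\lambda(x^6)=1$. Then $\lambda(y^3)=-1$. The bases above show that $(u,v)\mapsto\lambda(uv)$ is a perfect pairing $R_j\times R_{-j}\to\cO$ for each $j$. So $\Lambda$ is a symmetric $\cO$-algebra, which gives the first assertion and shows that $A$ is symmetric.

Write $H^n=\Hom(T,T[n])$. By duality and universal coefficients,
\[
H^n\cong\Hom_\cO(H^{-n},\cO)\oplus\Ext^1_\cO(H^{1-n},\cO).
\]
For $n\geq1$ the left side is zero, so $H^{-n}$ is torsion and $H^{1-n}$ is free. Hence $H^0$ is free and all other $H^n$ vanish. It follows that $\Hom^\bullet(\overline T,\overline T)=\Hom^\bullet(T,T)/t$ has cohomology only in degree zero. Also $A\in\thick(\overline T)$, since $\Lambda\in\thick(T)$.
\end{proof}

In each complex displayed below, the rightmost term is in degree zero. Define
\begin{gather*}
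Y_1=[P_1\xrightarrow{(x,\,y^2)}P_2\oplus P_5],\qquad Y_3=[P_3\xrightarrow{(x,\,y)}P_4\oplus P_5],\\
X'=[P_1\xrightarrow{x}P_2],\qquad X''=[P_1\xrightarrow{x}P_2\xrightarrow{y}P_4],\qquad B_j=[P_j\xrightarrow{y}P_{j+2}].
\end{gather*}
Put $N=P_0\oplus P_2\oplus P_4\oplus Y_1\oplus Y_3$ and
\[
T_0=\Lambda,\qquad T_1=N\oplus P_5,\qquad T_2=N\oplus X',\qquad T_3=N\oplus X''.
\]

\begin{lemma}\label{l:mutations}
For $l=0,1,2$, the complex $T_{l+1}$ is a left mutation of $T_l$. In particular, all four complexes are tilting.
\end{lemma}

\begin{proof}
Let $j\in\{0,2,4,5\}$. Every map $P_1\to P_j$ lies in $xR+y^2R$, and every map $P_3\to P_j$ lies in $xR+yR$. So the differentials of $Y_1$ and $Y_3$ are left $\add(P_0\oplus P_2\oplus P_4\oplus P_5)$-approximations. This settles $l=0$.

The inclusion $\iota\colon P_5\to Y_1$ has cone $X'$. Every map from $P_5$ to a $P_j$ with $j$ even factors through $x\colon P_5\to P_0$, and so does the endomorphism $x^6$ of $P_5$. The map $x$ factors through $\iota$ because $xy^2=0$. The inclusion $P_5\to Y_3$ also factors through $\iota$, by the chain map $Y_1\to Y_3$ which is $y$ on $P_1$, zero on $P_2$ and the identity on $P_5$. As $\End(P_5)=\cO\oplus\cO x^6$, every map $P_5\to N$ factors through $\iota$. This settles $l=1$.

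The map $y\colon X'\to P_4$ has cone $X''$. Let $Q$ be one of the five summands of $N$. Consider a chain map $X'\to Q$ with components $u\colon P_1\to Q^{-1}$ and $v\colon P_2\to Q^0$. If $Q$ is $Y_1$ or $Y_3$, the $P_5$-component of the equation $d_Qu=vx$ shows that $y^2u$ or $yu$ lies in $xR\cap yR=0$. So $u\in xR$, and after a homotopy we may assume $u=0$. For the other summands $u=0$ already. Now $vx=0$, so $v$ factors through $y\colon P_2\to P_4$. This settles $l=2$.

The last assertion follows from Theorem \ref{t:tilting}(1) and Lemma \ref{l:duality}.
\end{proof}

Let $\cN=\thick(N)$. Modulo $P_0,P_2,P_4$, the complexes $Y_3$ and $Y_1$ are the cones of $y\colon P_3\to P_5$ and $y^2\colon P_1\to P_5$. By the octahedral axiom,
\begin{equation}\label{e:N}
\cN=\thick(P_0,P_2,P_4,B_1,B_3).
\end{equation}

\begin{lemma}\label{l:twist}
There is a triangle autoequivalence $\Phi$ of $K^b(\proj\Lambda)$ such that $\Phi(P_5)\cong X''$ and $\Phi(U)\cong U$ for every $U\in\cN$.
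\end{lemma}

\begin{proof}
Let $\varepsilon\colon X''\to P_5$ be given by $x\colon P_4\to P_5$. Its cone is
\[
W=[P_1\xrightarrow{x}P_2\xrightarrow{y}P_4\xrightarrow{x}P_5].
\]
The cohomology of $\Hom^\bullet(P_j,W)$ is $(yR)_{1-j}$ in degree $-3$, is $(R/xR)_{5-j}$ in degree $0$, and is zero elsewhere. Both groups vanish for even $j$. The map $y\colon P_j\to P_{j+2}$ induces on them multiplication by $y$, which is bijective unless $j=5$. By \eqref{e:N}, we get $\RHom(N,W)=0$. By Lemma \ref{l:duality}, also $\RHom(W,N)=0$. So $\varepsilon$ induces bijections
\begin{equation}\label{e:bijections}
\Hom(N,X'')\cong\Hom(N,P_5),\qquad\Hom(P_5,N)\cong\Hom(X'',N).
\end{equation}

We claim that every endomorphism of $P_5$ or of $X''$ is the sum of a scalar in $\cO$ and a map factoring through $P_0$. For $P_5$ this holds because $R_0=\cO\oplus\cO x^6$. Let $(u_1,u_2,u_4)$ be a chain endomorphism of $X''$. After subtracting a scalar we have $u_1\in xR$, and a homotopy makes $u_1=0$. Then $u_2x=0$, so $u_2\in yR$, and a second homotopy makes $u_2=0$. Now $u_4y=0$, so $u_4\in\cO x^6$. The endomorphism then factors through $x^2\colon X''\to P_0$, as claimed.

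By Lemma \ref{l:duality}, the rings $\End(T_1)$ and $\End(T_3)$ embed in $\End((T_1)_K)$ and $\End((T_3)_K)$. The complex $W_K$ is a sum of shifts of $V_1$. So $\mathrm{id}_N\oplus\varepsilon\colon T_3\to T_1$ induces isomorphisms on the isotypic components of $V_0$ and $V_2$. The $V_1$-components of $N_K$, $(P_5)_K$ and $X''_K$ are $0$, $V_1$ and $V_1[2]$. We identify $\End((T_1)_K)$ with $\End((T_3)_K)$ using $\mathrm{id}_N\oplus\varepsilon$ on the first two components and $\End(V_1)=K=\End(V_1[2])$ on the third.

This identification is the identity on $\End(N)$, extends the bijections \eqref{e:bijections}, and matches the identity of $P_5$ with that of $X''$. By the claim, it restricts to an isomorphism of $E=\End(T_1)$ with $\End(T_3)$.

Use this isomorphism in Theorem \ref{t:tilting}(2) to obtain complexes of $E$-$\Lambda$-bimodules $\widetilde T_1$ and $\widetilde T_3$. Put
\[
\Phi=(-\Lo_E\widetilde T_3)\circ(-\Lo_E\widetilde T_1)^{-1}.
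\]
Then $\Phi(P_5)\cong X''$. Let $e\in E$ be the projection onto $N$. The complex of $eEe$-$E$-bimodules $\RHom_\Lambda(\widetilde T_1,e\widetilde T_3)$ has cohomology only in degree zero. This cohomology is $eE$ with its usual bimodule structure, because our isomorphism is the identity on $\End(N)$. Tensoring with $\widetilde T_1$ gives $e\widetilde T_3\cong e\widetilde T_1$ in the derived category of $eEe$-$\Lambda$-bimodules. Each object of $\cN$ has the form $U'\Lo_{eEe}e\widetilde T_1$ with $U'\in K^b(\proj eEe)$, and $\Phi$ sends it to the isomorphic object $U'\Lo_{eEe}e\widetilde T_3$.
\end{proof}

The weight shift $(1)$ is an autoequivalence sending $P_j$ to $P_{j+1}$. Put $\Psi=(1)\circ\Phi\circ(-1)$.

\begin{lemma}\label{l:commute}
Let $g$ be a word in $\Phi^{\pm1}$ and $\Psi^{\pm1}$ in which both exponent sums are zero. Then $g(\Lambda)\cong\Lambda$.
\end{lemma}

\begin{proof}
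Let $\cM=\thick(P_1,P_3,P_5,B_2)$. It is generated by $B_1,B_2,B_3$ together with any one of $P_1,P_3,P_5$. The functor $\Phi$ fixes $B_1,B_2,B_3\in\cN$ and sends $P_5$ to $X''$. The triangle $B_2\to X''\to P_1[2]\to B_2[1]$ then shows that $\Phi(\cM)=\cM$. By conjugation, $\Psi$ preserves $\cM(1)$. From \eqref{e:N} we obtain
\[
\cM\subseteq\thick(P_1,P_3,P_5,B_2,B_4)=\cN(1),\qquad\cM(1)=\thick(P_0,P_2,P_4,B_3)\subseteq\cN.
\]
So $\Psi$ acts trivially on the isomorphism classes in $\cM$, and $\Phi$ acts trivially on those in $\cM(1)$. Hence $g$ acts trivially on both sets. Each $P_j$ lies in $\cM$ or in $\cM(1)$.
\end{proof}

These lemmas combine with the projection of \S\ref{ss:orders} as follows.

\begin{theorem}\label{t:main}
Let $A$ be the symmetric algebra defined above and let $\cD=D^b(\modu A)$. The fundamental group of $\Stab^\circ(\cD)$ maps onto a free group of infinite rank. In particular, $\Stab^\circ(\cD)$ is not simply connected, and its first Betti number is infinite.
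\end{theorem}

\begin{proof}
Let $\Omega=\CC\setminus\{0,-1\}$. By Proposition \ref{p:projection} and \eqref{e:relation}, there is a continuous map
\[
\rho\colon\Stab^\circ(\cD)\to\Omega,\qquad\rho(\sigma)=Z(\gamma_1)/Z(\gamma_2).
\]
We have $\rho(\sigma_A)=1$. The group $\Pi=\pi_1(\Omega,1)$ is free of rank two, so $[\Pi,\Pi]$ is free of infinite rank. We show that $[\Pi,\Pi]$ is the image of $\rho_*$.

The functions $\rho$ and $1+\rho=Z(\gamma_0)/Z(\gamma_2)$ have the continuous arguments $\pi(\phi_{V_1}-\phi_{V_2})$ and $\pi(\phi_{V_0}-\phi_{V_2})$. So the image of any loop has winding number zero about $0$ and about $-1$. Its class therefore lies in $[\Pi,\Pi]$.

For the reverse inclusion, let $T\in K^b(\proj\Lambda)$ have class $\sum_jc_j[P_j]$, and put
\[
r(T)=(c_1+c_3+c_5,\ c_0+c_2+c_4).
\]
For tilting $T$ this equals $([\overline T](\gamma_1),[\overline T](\gamma_2))$. The group $K_0(\proj\Lambda)$ is generated by the summands of $T_1$, and $r(X'')=r(P_5)$. So $\Phi$ preserves $r$. The shift $(1)$ exchanges the two coordinates of $r$, so $\Psi$ preserves $r$ as well.

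Consider the sequence of tilting complexes
\begin{equation}\label{e:walk}
T_0,\qquad T_1,\qquad T_2,\qquad T_3\cong\Phi(T_1),\qquad\Phi(T_0).
\end{equation}
By Lemma \ref{l:mutations}, the first three steps are left mutations and the last is the reverse of one. Applying Lemma \ref{l:path} to the reductions, we get a path from $\sigma_A$ to $\sigma_{\overline{\Phi(\Lambda)}}$. The values of $r$ on \eqref{e:walk} are
\[
(3,3),\qquad(1,5),\qquad(-1,6),\qquad(1,5),\qquad(3,3).
\]
For a left mutation from $(p,q)$ to $(p',q')$, the map $\rho$ sends the path of Lemma \ref{l:path} to
\[
s\longmapsto\frac{p+\ii sp'}{q+\ii sq'},\qquad0\leq s\leq\infty.
\]
Here $q,q'>0$, so this is a semicircle from $p/q$ to $p'/q'$. It lies in the upper half-plane if $p'/q'>p/q$ and in the lower half-plane if $p'/q'<p/q$.

Thus $\rho$ sends our path to a loop $a$ based at $1$. The loop runs from $1$ to $\frac15$, passes below $0$ to $-\frac16$, passes above $0$ back to $\frac15$, and retraces its first arc. It lies in the closed unit disc and winds once around $0$. Applying $(1)$ to \eqref{e:walk} gives a sequence from $\Lambda$ to $\Psi(\Lambda)$, whose path is sent to the loop $b=1/a$.

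The subsets $\{|z|\leq1\}$ and $\{|z|\geq1\}$ of $\Omega$ meet in an open arc. Their fundamental groups are infinite cyclic, generated by $a$ and $b$ respectively. By van Kampen's theorem, $a$ and $b$ form a free basis of $\Pi$.

Let $h$ be any word in $\Phi^{\pm1}$ and $\Psi^{\pm1}$. It preserves tilting complexes, triangles of the form \eqref{e:two-term}, and $r$. Applying $h$ to our two sequences therefore gives paths from $\sigma_{\overline{h(\Lambda)}}$ to $\sigma_{\overline{h\Phi(\Lambda)}}$ and to $\sigma_{\overline{h\Psi(\Lambda)}}$, which $\rho$ again sends to $a$ and $b$. Concatenating such paths and their reverses, we lift any word $w(a,b)$ to a path from $\sigma_A$ to $\sigma_{\overline{g(\Lambda)}}$, where $g=w(\Phi,\Psi)$. If $w(a,b)\in[\Pi,\Pi]$, both exponent sums vanish, and the path is closed by Lemma \ref{l:commute}.
\end{proof}

The category $\cD$ has objects with non-zero extensions in infinitely many degrees. This feature is not needed for the conclusion.

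\begin{corollary}\label{c:CY}
There is a $4$-Calabi--Yau triangulated category $\cC$ with $K_0(\cC)\cong\ZZ^6$ and $\dim_k\bigoplus_n\Hom(M,M'[n])<\infty$ for all $M,M'\in\cC$, such that a component of $\Stab(\cC)$ is homeomorphic to $\Stab^\circ(\cD)$.
\end{corollary}

\begin{proof}
Let $\Sigma=k[[x,y]][\xi]$, where $\xi$ is a polynomial variable of weight $3$ and cohomological degree $-1$. Give it the $k[[x,y]]$-linear differential with $\partial(\xi^{2n})=0$ and $\partial(\xi^{2n+1})=xy\,\xi^{2n}$. Let $\Gamma=\bigoplus_{j,l\in\ZZ/6}\Sigma_{l-j}$ be the dg algebra obtained from $\Sigma$ as $\Lambda$ was obtained from $R$. Let $\cC\subseteq D(\Gamma)$ consist of the dg modules with finite-dimensional total cohomology. Since $H^0(\Gamma)=\Lambda$, the category $\cC$ has a bounded $t$-structure whose heart consists of the finite-dimensional $\Lambda$-modules. So $K_0(\cC)=K_0(\cD)$.

The simple modules are obtained from projective ones by taking successive cones of $x$, $y$ and $\xi$. Hence all objects of $\cC$ are perfect, which gives the finiteness assertion.

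The algebra $\Sigma$ is finitely generated and semifree over the central subalgebra $C=k[[x^6,y^3]][\xi^2]$, with basis $x^\alpha y^\beta\xi^\delta$ for $\alpha\leq5$, $\beta\leq2$, $\delta\leq1$. The coefficient of $x^5y^2\xi$, a monomial of weight zero, vanishes on boundaries and defines a perfect graded-symmetric pairing. So $\Gamma\cong\Hom_C(\Gamma,C)[1]$ as dg bimodules. The Koszul resolution gives $\RHom_C(k,C)\cong k[-5]$. By local duality, for $M\in\cC$,
\[
\RHom_\Gamma(M,\Gamma)\cong\RHom_C(M,C)[1]\cong M^*[-4],
\]
where $^*$ is the $k$-dual. As $M$ is perfect, we get $\RHom(M,M')\cong\RHom(M',M)^*[-4]$ naturally in $M,M'\in\cC$. Thus $\cC$ is $4$-Calabi--Yau.

Let $f_*\colon D(A)\to D(\Gamma)$ be restriction along $\Gamma\to\Lambda\to A$, with left adjoint $f^*$. The functor $f_*$ preserves coproducts and detects zero objects, and the preimage of $\cC$ is $\cD$. For $M\in\cC$ there are triangles
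\begin{equation}\label{e:koszul}
M[2]\xrightarrow{\xi^2}M\to M\Lo_\Gamma\Lambda,\qquad M\Lo_\Gamma\Lambda\xrightarrow{t}M\Lo_\Gamma\Lambda\to f_*f^*M.
\end{equation}
So $f^*(\cC)\subseteq\cD$, and $f_*f^*$ is right $t$-exact for every $t$-structure on $\cC$. Under these hypotheses, \cite[Theorem 2.1.2]{Po} states that the preimage under $f_*$ of a $t$-structure on $\cC$ is a $t$-structure on $\cD$.

Apply this to the $t$-structures $(\cP(>\phi),\cP(\leq\phi))$ of a point $\sigma=(Z,\cP)$ of $\Stab(\cC)$. It follows that the preimages of the $\cP(\phi)$ form a slicing of $\cD$, and that $f_*$ preserves HN filtrations. Together with $Z$, this slicing is a point $\sigma^\flat$ of $\Stab(\cD)$. Clearly $d(\sigma^\flat,\tau^\flat)\leq d(\sigma,\tau)$.

Let $M\in\cC$ be $\sigma$-stable of phase $\phi$. The endomorphism $t$ of $M$ is nilpotent, hence zero. Take cohomology in \eqref{e:koszul} with respect to the heart $\cP((\phi-1,\phi])$. We find
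\[
M\cong H^0(f_*f^*M)\cong f_*H^0(f^*M).
\]
So every stable object is in the image of $f_*$. With $\eta=d(\sigma^\flat,\tau^\flat)$, this gives $|\phi^\pm_\tau(M)-\phi|\leq\eta$ and $m_\tau(M)\leq e^\eta m_\sigma(M)$. An arbitrary non-zero object is an iterated extension of its $\sigma$-stable factors. Using Theorem \ref{t:stab}(3), we see that it satisfies
\[
\phi^+_\tau\leq\phi^+_\sigma+\eta,\qquad\phi^-_\tau\geq\phi^-_\sigma-\eta,\qquad m_\tau\leq e^\eta m_\sigma.
\]
Exchanging $\sigma$ and $\tau$, we conclude that $d(\sigma,\tau)\leq\eta$.

Thus $\sigma\mapsto\sigma^\flat$ is an isometric embedding. It sends the component of the standard heart of $\cC$ into $\Stab^\circ(\cD)$. The image is open by Theorem \ref{t:stab}(1) and closed by Theorem \ref{t:stab}(2), so it is all of $\Stab^\circ(\cD)$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(1)] The example has a geometric reading, which the proofs do not use. The algebra $A$ is the Brauer graph algebra of a graph on the torus with three vertices and three quadrilateral faces, and the mutations in Lemma \ref{l:mutations} are composed of Kauer's moves \cite{Ka}. In the surface models of \cite{HKK,OZ}, one may view the numbers $Z(\gamma_l)$ as residues at three simple poles, \eqref{e:relation} as the residue theorem, and $\Phi,\Psi$ as Dehn twists along disjoint curves.
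\item[(2)] The algebra $A$ has infinite global dimension. Our results say nothing about smooth projective varieties, and in particular nothing about Bridgeland's conjecture for K3 surfaces.
\end{itemize}
\end{remark}

\begin{thebibliography}{CHQY2}

\bibitem[AP]{AP} D. Abramovich and A. Polishchuk, \emph{Sheaves of $t$-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. \textbf{590} (2006).

\bibitem[AI]{AI} T. Aihara and O. Iyama, \emph{Silting mutation in triangulated categories}, J. Lond. Math. Soc. \textbf{85} (2012).

\bibitem[Ba]{Ba} A. Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. \textbf{375} (2019).

\bibitem[BB]{BB} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank $1$}, Duke Math. J. \textbf{166} (2017).

\bibitem[BLM+]{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES \textbf{133} (2021).

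\bibitem[BM]{BM} A. Bayer and E. Macr\`i, \emph{The space of stability conditions on the local projective plane}, Duke Math. J. \textbf{160} (2011).

\bibitem[BT]{BT} C. Brav and H. Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011).

\bibitem[Br07]{Br07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).

\bibitem[Br08]{Br08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008).

\bibitem[Br09]{Br09} T. Bridgeland, \emph{Spaces of stability conditions}, Algebraic Geometry, Seattle 2005, Proc. Sympos. Pure Math. \textbf{80}, Part 1, 2009.

\bibitem[CHQY1]{CHQY1} D. Chen, J. Huang, Y. Qiu and F. Yu, \emph{Non-asphericity of strata of genus-one differentials and stability spaces}, arXiv:2606.24135.

\bibitem[CHQY2]{CHQY2} D. Chen, J. Huang, Y. Qiu and F. Yu, \emph{Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory}, arXiv:2612.02401.

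\bibitem[HKK]{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem[HKM]{HKM} M. Hoshino, Y. Kato and J. Miyachi, \emph{On $t$-structures and torsion theories induced by compact objects}, J. Pure Appl. Algebra \textbf{167} (2002).

\bibitem[Ik]{Ik} A. Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. \textbf{244} (2021).

\bibitem[Ka]{Ka} M. Kauer, \emph{Derived equivalence of graph algebras}, Contemp. Math. \textbf{229} (1998).

\bibitem[Ke]{Ke} B. Keller, \emph{Bimodule complexes via strong homotopy actions}, Algebr. Represent. Theory \textbf{3} (2000).

\bibitem[KQ]{KQ} A. King and Y. Qiu, \emph{Cluster exchange groupoids and framed quadratic differentials}, Invent. Math. \textbf{220} (2020).

\bibitem[La]{La} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

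\bibitem[LM]{LM} E. Looijenga and G. Mondello, \emph{The fine structure of the moduli space of abelian differentials in genus $3$}, Geom. Dedicata \textbf{169} (2014).

\bibitem[No]{No} A. Nordskova, \emph{Disconnected $\Stab(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[OZ]{OZ} S. Opper and A. Zvonareva, \emph{Derived equivalence classification of Brauer graph algebras}, Adv. Math. \textbf{402} (2022).

\bibitem[PSZ]{PSZ} D. Pauksztello, M. Saor\'in and A. Zvonareva, \emph{Contractibility of the stability manifold for silting-discrete algebras}, Forum Math. \textbf{30} (2018).

\bibitem[Po]{Po} A. Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007).

\bibitem[QW]{QW} Y. Qiu and J. Woolf, \emph{Contractible stability spaces and faithful braid group actions}, Geom. Topol. \textbf{22} (2018).

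\bibitem[Ri]{Ri} J. Rickard, \emph{Morita theory for derived categories}, J. Lond. Math. Soc. \textbf{39} (1989).

\bibitem[Wa]{Wa} B. Wajnryb, \emph{Artin groups and geometric monodromy}, Invent. Math. \textbf{138} (1999).

\bibitem[Wo]{Wo} J. Woolf, \emph{Some metric properties of spaces of stability conditions}, Bull. Lond. Math. Soc. \textbf{44} (2012).

\end{thebibliography}

\end{document}
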